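\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}
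\newcommand{\step}[2]{\medskip\noindent{\bf Step #1} (\emph{#2}).}

\begin{document}

\title[Non-proper momentum maps on cotangent bundles]
{Connectivity and convexity for non-proper momentum maps on cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A momentum map which is not proper can have disconnected fibers and a
non-convex image. We show that on a cotangent bundle $T^*Y$, and in
particular on $\R^{2n}$, symplectic rigidity takes the place of
properness. For every Hamiltonian circle action, the momentum map has
connected fibers and closed image. For every Hamiltonian action of a
$2$-torus, the image is convex. For a torus of any dimension, if the
closed convex hull of the image contains no line, then the closure of
the image is a rational polyhedral cone. Nothing is assumed about the
action at infinity. The bounds on the dimension of the torus are sharp:
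we construct a $2$-torus action on $\R^{10}$ with disconnected momentum
fibers, and a $3$-torus action on a cotangent bundle whose momentum
image has non-convex closure. The proofs rest on Smith theory for sheaf
quantizations of Hamiltonian flows.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a connected manifold of dimension $n\geq1$, without boundary
and possibly non-compact. Let $M=T^*Y$, with its canonical $1$-form
$\lambda$ and symplectic form $\omega=d\lambda$. The case $Y=\R^n$ is the
standard $\R^{2n}$. We count the empty set as connected.

\subsection{Definitions}

\begin{definition}
Let $\T=\ft/\Lambda$ be a compact torus. A smooth action of $\T$ on $M$,
with generators $X_\xi$, is \emph{Hamiltonian} if there is a
\emph{momentum map} $\Phi\colon M\to\ft^*$, meaning that
$\omega(X_\xi,\cdot)=-d\langle\xi,\Phi\rangle$ for all $\xi\in\ft$. We call
$\Phi$ \emph{normalized} if $\langle\xi,\Phi\rangle=\bar\lambda(X_\xi)$,
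where $\bar\lambda$ is the average of $\lambda$ over $\T$. When
$\T=\R/\Z$ we write $J$ for $\Phi$.
\end{definition}

We always normalize $\Phi$, which amounts to adding a constant. Then
$\langle\xi,\Phi\rangle$ vanishes at its critical points. For
$\xi\in\Lambda$ it equals the integral of $\lambda$ along the period one
orbits of $X_\xi$, since $\lambda-\bar\lambda$ is exact. The action need
not be a cotangent lift, and need not respect any structure at infinity.

\subsection{Proper momentum maps: the convexity theorem}

On a compact connected symplectic manifold, the momentum map of a torus
action has connected fibers and convex image, by Atiyah \cite{At} and
Guillemin--Sternberg \cite{GS}. The extensions to non-compact manifolds
known to us impose a condition on the action. Prato \cite{Pr} and
Hilgert--Neeb--Plank \cite{HNP} assume properness. Heinzner--Huckleberry
\cite{HH} treat holomorphic actions. Sjamaar \cite{Sj} and Knop \cite{Kn}
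treat, among other cases, cotangent lifts. The work closest to ours is by
Marinkovi\'c and Niederkr\"uger \cite{MN}. They obtain connected fibers for
circles, and convexity for $2$-tori, on manifolds with convex cylindrical
ends that are preserved by the action.

Pelayo, Ratiu and V\~u Ng\d{o}c \cite{PRV} studied integrable systems
$(J,H)$ in which $J$ generates a circle action but is not proper, as
happens for the spherical pendulum. Morse theory is then unavailable.
They therefore take the connectivity of the fibers of $J$ as a hypothesis,
and they find that the affine invariant replacing the momentum polygon can
be far from convex. Their non-convex examples are open subsets of
$S^2\times S^2$. The systems of mechanics which motivate them live on
cotangent bundles.

\subsection{Goal of this article}

We determine how much of the convexity theorem holds for \emph{arbitrary}
Hamiltonian torus actions on cotangent bundles. Connectivity holds in
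rank one and fails in rank two. Convexity holds in rank two and fails in
rank three. In every rank, the closure of the image is convex if its
closed convex hull contains no line. These are Theorems~\ref{A}, \ref{B}
and \ref{C}.

The idea is as follows. If a sublevel set of $J$ were disconnected, then
$J$ would have a mountain pass at infinity. For small $\varepsilon$, the
filtered Floer theory of the time-$\varepsilon$ map would detect it. The
time-one map is the identity, and the identity of a cotangent bundle has
no critical values at infinity. We transfer this property from a map to
its square root by Smith theory, and so reach $\varepsilon=2^{-k}$. The
transfer survives the passage to infinity because the error in Smith
localization is bounded in terms of $\dim Y$ alone.

Smith theory entered Floer theory through Seidel \cite{Se} and
Shelukhin--Zhao \cite{SZ}. Atallah--Shelukhin \cite{AS} applied it to
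finite order Hamiltonian diffeomorphisms of closed manifolds. We use
Tamarkin's sheaves \cite{Ta} in place of Floer complexes. The cyclic
symmetry of traces is exploited in this setting by Chiu \cite{Ch} and Zhang
\cite{Zh}, and localization for equivariant sheaves is explained in
\cite{Tr}. The morphism with which we detect a mountain pass is modelled on
Varolgunes' Mayer--Vietoris sequence \cite{Va}.

\section{Main results: Theorems \ref{A}, \ref{B}, \ref{C}}

\begin{theoremL}\label{A}
Let $J$ be the momentum map of any Hamiltonian circle action on $T^*Y$.
\begin{enumerate}[{\rm ({A}.i)}]
\item For every $c\in\R$, the sets $J^{-1}(c)$, $\{J\leq c\}$ and
$\{J\geq c\}$ are connected.
\item The image of $J$ is $\{0\}$, $[0,\infty)$, $(-\infty,0]$ or $\R$.
\end{enumerate}
\end{theoremL}

\begin{theoremL}\label{B}
Let $\Phi$ be the momentum map of any Hamiltonian action of a torus $\T$ on
$T^*Y$, and let $\Omega$ be its image.
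\begin{enumerate}[{\rm ({B}.i)}]
\item If $\dim\T\leq2$, then $\Omega$ is convex.
\item Let $\dim\T$ be arbitrary, and suppose that the closed convex hull of
$\Omega$ contains no line. Then the action has a fixed point, and
$\overline\Omega$ is the convex cone spanned by the weights at that point.
\end{enumerate}
\end{theoremL}

\begin{theoremL}\label{C}
There exist:
\begin{enumerate}[{\rm ({C}.i)}]
\item a Hamiltonian $\T^2$-action on the standard $\R^{10}$ whose momentum
map has disconnected fibers over a whole half-plane;
\item a Hamiltonian $\T^3$-action on $T^*(\T^3\times\R)$ whose momentum
image has non-convex closure;
\item a Hamiltonian $\T^2$-action on $T^*(\T^2\times\R)$ whose momentum
image is an open half-plane of irrational slope.
\end{enumerate}
\end{theoremL}

\begin{remark}
Theorem~\ref{A} depends on the symplectic structure and not only on the
topology. Remove the set $\{p\leq0,\ \operatorname{Im}w=0\}$ from
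$T^*S^1\times\C$. What remains is an exact symplectic manifold
diffeomorphic to $T^*S^1\times\C$, on which $J=p$ has disconnected fibers.
So it is not symplectomorphic to any cotangent bundle. By contrast, we
obtain Theorem~\ref{C} by showing that some analogous subsets of
irrational slope can be removed without changing the symplectic manifold.
\end{remark}

\begin{corollary}\label{semitoric}
Let $(J,H)$ be an integrable system on the cotangent bundle of a surface,
where $J$ generates a circle action. Then the connectivity required in
hypothesis {\rm (H.iv)} of \cite{PRV} holds automatically. If the system is
generalized semitoric and has no focus-focus points, then its cartographic
projection is convex. The closure of this projection is a translate of a
rational polyhedral cone, or a half-plane or strip of irrational slope.
\end{corollary}

\begin{proof}
The first claim is (A.i). When there are no focus-focus points, the
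cartographic map $f$ of \cite[Section~4]{PRV} is a diffeomorphism, and
$f\circ(J,H)$ is a momentum map of a $\T^2$-action. Apply (B.i). If the
closure of the image contains no line, apply (B.ii). Otherwise it is the
plane, a half-plane or a strip, and (A.ii) excludes strips of rational
slope.
\end{proof}

We do not prove convexity of the cartographic projection in the presence of
focus-focus points. The next corollary is deduced in
Section~\ref{sec:liouville}.

\begin{corollary}\label{liouville}
Theorems~\ref{A} and \ref{B} hold on every connected Liouville manifold
whose tangent bundle is stably the complexification of a real bundle.
\end{corollary}

\section{Hamiltonian flows and sheaves}\label{sec:sheaves}

This section fixes notation and collects known results.

\subsection{Kernels}

Let $\kk=\mathbb F_2$. A \emph{sheaf} is an object of the unbounded derived
category of sheaves of $\kk$-vector spaces, and all functors and colimits
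are derived. We use the microsupport $\MS$ of \cite{KS}; see \cite{RS} for
the unbounded case. The microsupport of a colimit lies in the closure of
the union of the microsupports.

Let $(s;\sigma)$ be coordinates on $T^*\R$. For a manifold $X$, Tamarkin's
category $\cT(X)$ consists of the sheaves $F$ on $X\times\R$ such that
$\MS(F)\subset\{\sigma\geq0\}$ and the $!$-direct image of $F$ to $X$ is
zero \cite{Ta,GuS}. Such a sheaf vanishes over any open subset of $X$ above
which $\MS(F)$ misses $\{\sigma>0\}$. Translation by $c$ in $s$ is denoted
$\sT_c$. For $c\geq0$ there is a natural morphism
$\tau_c\colon F\to\sT_cF$.

For $F\in\cT(Y\times X)$, let $\ms F\subset M$ be the closure of the set of
points $(y,\eta/\sigma)$, where $(y;\eta)$ is the $T^*Y$-component of a
point of $\MS(F)$ with $\sigma>0$. A \emph{kernel} is an object of
$\cT(Y\times Y)$; here $\ms$ refers to the first factor. Kernels act on
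$\cT(Y\times X)$ by composition in $Y$ and convolution in $s$, and we write
this action as a product. It commutes with colimits. The unit is
$\one=\kk_{\Delta\times[0,\infty)}$, where $\Delta$ is the diagonal.

In (S.1)--(S.3), every Hamiltonian is compactly supported up to a constant,
$\varphi^t_H$ is its flow, and ``commute'' means Poisson commute. These
three facts come from \cite{GKS}; see also \cite{Ku,KSZ}.

\begin{enumerate}[(S.1)]
\item Each $H$ has an invertible kernel $K_H$, with
$\ms(K_HF)=\varphi^1_H(\ms F)$. Constants give $K_c=\sT_c\one$, and
$K_{H+H'}\simeq K_HK_{H'}$ when $H$ and $H'$ commute. The points of
$\MS(K_H)$ with $\sigma>0$ are the
$(y',y,s;\sigma\eta',-\sigma\eta,\sigma)$ such that
\[
(y',\eta')=\varphi^1_H(y,\eta),\qquad
s=\int_0^1\bigl(H-\lambda(X_H)\bigr)(\varphi^t_H(y,\eta))\,dt .
\]
We call $s$ the \emph{action}.
\item If $H$ and $H'$ commute and $H\leq H'$ near $\ms F$, there is a
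\emph{continuation morphism} $K_HF\to K_{H'}F$. It is natural in $F$,
transitive within a commuting family, and compatible with products. For
constants it is $\tau$. It is an isomorphism if $H=H'$ near $\ms F$.
\item If $\Psi\colon M\to\ft^*$ has commuting components, then the kernels
$K_{\langle t,\Psi\rangle}$ form a family
$\mathbf K_\Psi\in\cT(Y\times Y\times\ft)$. The $\ft^*$-component of a
covector in $\MS(\mathbf K_\Psi F)$ lies in $-\sigma\Psi(\ms F)$. If the
components of $\Psi$ and $\Psi'$ all commute and $\Psi=\Psi'$ near $\ms F$,
then $\mathbf K_\Psi F\simeq\mathbf K_{\Psi'}F$, naturally in $F$.
\end{enumerate}

For compactly supported $H\geq0$, let $D_H$ be the fiber of
$\one\to K_H$. For an open set $U\Subset M$, let $\cT_U$ be the left
orthogonal of the objects $F$ with $\ms F\cap U=\varnothing$. We need the
microlocal projectors of \cite{Ta,Ch,Zh}, and the following consequences
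of their description as colimits of kernels $D_H$ in \cite{Ku,KSZ}.

\begin{enumerate}[(S.1)]\setcounter{enumi}{3}
\item There is a morphism of kernels $P_U\to\one$ such that $P_UF\in\cT_U$
and the cone of $P_UF\to F$ has $\ms$ disjoint from $U$. Every $F\in\cT_U$
has $\ms F\subset\overline U$. Every $F$ for which $\ms F$ is a compact
subset of $U$ lies in $\cT_U$. If $\supp H\subset U$ then $D_H\in\cT_U$; in
particular $\ms D_H\subset\supp H$.
\end{enumerate}

Thus a morphism from an object of $\cT_U$ to $\one$ lifts uniquely to $P_U$.

\subsection{Traces}

The \emph{trace} $\Tr B\in\cT(\mathrm{pt})$ of a kernel $B$ is the
$!$-direct image to $\R$ of $B|_{\Delta\times\R}$. For $I=(a,b]$, put
\[
V_I(B):=R\Gamma_c(\Delta\times I;B)=R\Gamma_c(I;\Tr B).
\]
This is the fiber of the map $(\Tr B)_b\to(\Tr B)_a$ induced by
$\tau_{b-a}$. It vanishes if $\Tr B$ is locally constant near $[a,b]$.
Verdier duality gives, up to shifts in degree,
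\begin{equation}\label{dual}
\begin{aligned}
\Hom^*(B,\kk_{\Delta\times[a,b)})&\simeq H^*V_I(B)^\vee,\\
\Hom^*(B,\one)&\simeq\Hom^*(\Tr B,\kk_{[0,\infty)}).
\end{aligned}
\end{equation}
If $C>b-a$, then $\tau_C$ vanishes on $\kk_{\Delta\times[a,b)}$. By
\eqref{dual}, $\tau_C$ then induces zero on $H^*V_I$.

\subsection{Fourier transform}

For $F\in\cT(X\times\ft)$, define $\widehat F\in\cT(X\times\ft^*)$ as the
$!$-direct image along $\ft$ of the inverse image of $F$ under
$(x,t,\alpha,s)\mapsto(x,t,s+\langle t,\alpha\rangle)$. The next fact is
from \cite[Section~3]{Ta}.

\begin{enumerate}[(S.1)]\setcounter{enumi}{4}
\item The $!$-direct image of $\widehat F$ along $\ft^*$ is
$F|_{t=0}[-\dim\ft]$. Let $Z\subset\ft^*$ be closed. If the
$\ft^*$-component of every covector of $\MS(F)$ with $\sigma>0$ lies in
$-\sigma Z$, then $\widehat F$ vanishes outside $Z$.
\end{enumerate}

\section{Absence of critical values at infinity}\label{sec:key}

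Fix a Hamiltonian action of $\T$ on $M$ and a smooth proper invariant
function $\varrho\colon M\to[0,\infty)$. Put $U_m=\{\varrho<m\}$ and
$P_m=P_{U_m}$. Then $\colim P_m=\one$, because the cone of
$\colim P_m\to\one$ has empty $\ms$. A \emph{cut-off} is a compactly
supported smooth function of $\varrho$ with values in $[0,1]$. Cut-offs
commute with each other and with $\Phi$.

Choose cut-offs $\chi_m$ equal to $1$ near $\overline U_m$. By (S.3) and
(S.4) there are morphisms
$\mathbf K_{\chi_m\Phi}P_m\simeq\mathbf K_{\chi_{m+1}\Phi}P_m\to
\mathbf K_{\chi_{m+1}\Phi}P_{m+1}$. Define
\[
\mathbf A:=\colim_m\mathbf K_{\chi_m\Phi}P_m\in\cT(Y\times Y\times\ft),
\]
and let $A_t$ be its restriction to $t\in\ft$. When applied to
$F\in\cT_{U_m}$, this system is constant from the $m$-th term on. So for
any cut-off $\chi$ equal to $1$ near $\overline U_m$,
\begin{equation}\label{local}
\mathbf AF\simeq\mathbf K_{\chi\Phi}F,\qquad\text{naturally in }F\in\cT_{U_m}.
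\end{equation}
Call $t\in\ft$ \emph{dyadic} if $2^kt\in\Lambda$ for some $k\geq0$.

\begin{proposition}\label{key}
Let $t$ be dyadic. For every $l$ and every $R>0$ there is $m>l$ such that
\[
H^*V_I(A_tP_l)\longrightarrow H^*V_I(A_tP_m)
\]
is zero for all $I=(a,b]$ with $[a,b]\subset[-R,R]\setminus\{0\}$.
\end{proposition}

It matters that one $m$ serves for all $I$, however close to $0$. The
proof uses the following lemma.

\begin{lemma}\label{smith}
Let $N=4n+7$, let $B_0\to\dots\to B_N$ be morphisms of kernels, and let
$I=(a,b]$. If each map $H^*V_{2I}(B_iB_i)\to H^*V_{2I}(B_{i+1}B_{i+1})$ is
zero, then $H^*V_I(B_0)\to H^*V_I(B_N)$ is zero.
\end{lemma}

\begin{proof}
Let $G=\Z/2$. For a complex $W$ of $\kk[G]$-modules, put
$H_G^*(W)=\operatorname{Ext}^*_{\kk[G]}(\kk,W)$. This is a module over
$H_G^*(\kk)=\kk[u]$, and the sequence
\begin{equation}\label{gysin}
H_G^{*-1}(W)\xrightarrow{\ u\ }H_G^*(W)\longrightarrow H^*(W)
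\end{equation}
is exact. Consider the spaces
\[
X_1=(Y\times I)^2,\qquad
X_2=\{(y_1,s_1,y_2,s_2)\in(Y\times\R)^2\mid s_1+s_2\in2I\},
\]
on which $G$ exchanges $(y_1,s_1)$ and $(y_2,s_2)$. A kernel $B$ defines
$G$-equivariant sheaves on $X_1$ and $X_2$, with respective stalks
\[
B_{(y_1,y_1,s_1)}\otimes B_{(y_2,y_2,s_2)}\qquad\text{and}\qquad
B_{(y_1,y_2,s_1)}\otimes B_{(y_2,y_1,s_2)}.
\]
In both spaces the fixed set is $X_0=Y\times I$, and the two equivariant
sheaves have the same restriction to it. Taking $R\Gamma_c$ over the three
spaces gives morphisms
\[
W_1(B)\longrightarrow W_0(B)\longleftarrow W_2(B)
\]
in the derived category of $\kk[G]$. They are functorial in $B$, since
tensor products over a field preserve quasi-isomorphisms. Here $W_1(B)$ is
$V_I(B)^{\otimes2}$ with the exchange action, and the underlying complex of
$W_2(B)$ is $V_{2I}(BB)$.

The fibers of the two morphisms are obtained by applying $R\Gamma_c$ to
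equivariant sheaves on the free $G$-spaces $X_i\setminus X_0$. On such
sheaves $u$ acts through a class in $H^1((X_i\setminus X_0)/G;\kk)$. These
quotients have dimension $2n+2$, so $u^\nu$ acts as zero for $\nu=2n+3$.
Hence $u^\nu$ kills the kernel and the cokernel of both maps on $H_G^*$,
whatever $B$ is.

Let $x\in H^jV_I(B_0)$, with image $x'\in H^jV_I(B_N)$. The class
$x\otimes x\in H_G^{2j}(W_1(B_0))$ has an image $\alpha$ in
$H_G^*(W_0(B_0))$, and $u^\nu\alpha$ lifts to $H_G^*(W_2(B_0))$. By the
hypothesis and \eqref{gysin}, each of the $N$ transition maps sends all of
$H_G^*(W_2)$ into the multiples of $u$. So the image of $u^\nu\alpha$ in
$H_G^*(W_0(B_N))$ equals $u^N\alpha'$ for some $\alpha'$. Lift
$u^\nu\alpha'$ to $\zeta\in H_G^*(W_1(B_N))$. Then
$u^{2\nu}(x'\otimes x')+u^N\zeta$ maps to zero in $H_G^*(W_0(B_N))$, and
therefore
\[
u^{3\nu}(x'\otimes x')=u^{N+\nu}\zeta .
\]
If $x'\neq0$, choose $f\colon V_I(B_N)\to\kk[-j]$ with $f(x')=1$. Applying
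$f\otimes f$ gives $u^{3\nu}\in u^{N+\nu}\kk[u]$. This is false, because
$N=2\nu+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
The first two steps treat $t\in\Lambda$.

\step{1}{For $t\in\Lambda$, the kernel $A_t$ is the tensor product of $\one$
with a locally constant sheaf}
Write $K_m=K_{\chi_m\langle t,\Phi\rangle}$; its flow preserves every $U_l$.
The cone of $K_mP_m\to A_t$ is the colimit over $m'$ of
$K_{m'}\operatorname{cone}(P_m\to P_{m'})$, so its $\ms$ misses $U_m$. The
same holds for the cone of $K_mP_m\to K_m$. Thus $\MS(A_t)$ and $\MS(K_m)$
have the same points with $\sigma>0$ over $U_m$.

On $U_m$ the time-one map is the identity, and the action is zero by the
normalization of $\Phi$. It follows that $A_t$ vanishes off
$\Delta\times\R$. As a sheaf on $Y\times\R$, it satisfies
$\MS(A_t)\cap\{\sigma>0\}\subset\{s=0,\ \eta=0\}$. By Lemma~\ref{const},
$A_t\simeq\cE\boxtimes\kk_{[0,\infty)}$ for a sheaf $\cE$ on $Y$. The
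condition $\eta=0$ says that $\cE$ is locally constant. So $A_tB$ is the
tensor product of $B$ with the inverse image of $\cE$ from the first
factor.

\step{2}{Proof for $t\in\Lambda$}
Fix $C>2R$. Choose a compactly supported $H_0\colon M\to[0,1]$ which equals
$1$ near a fiberwise star-shaped compact set containing $\overline U_l$,
and whose only critical values are $0$ and $1$. (Compose a proper function
with a step function that decreases on an interval of regular values.) Put
$H(y,\eta)=CH_0(y,\eta/\kappa)$, with $\kappa\geq1$. Then $H=C$ near
$\overline U_l$, and the flow of $H$ is conjugate to that of
$(C/\kappa)H_0$. For large $\kappa$, every fixed point of $\varphi_H^1$ is
therefore a critical point of $H$, and has action $0$ or $C$.

We claim that $\Tr(A_tD_H)$ is locally constant outside $\{0,C\}$. By
Step~1, $\MS(A_tD_H)\subset\MS(\one)\cup\MS(K_H)$. Its points with $s\neq0$
and $\sigma>0$ therefore come from the graph of $\varphi^1_H$ over the
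compact set $\supp H$. Apply the estimate for restriction to
$\Delta\times\R$ \cite[Corollary~6.4.4]{KS}. Then apply the estimate for the
direct image to $\R$ \cite[Proposition~5.4.4]{KS}, which is proper on the
support since $\ms D_H$ is compact. We find that a point
$(s;\sigma)\in\MS(\Tr(A_tD_H))$ with $s\neq0$ and $\sigma>0$ gives a fixed
point of action $s$. This proves the claim. So $V_I(A_tD_H)=0$ for all the
intervals $I$ in the statement.

Choose $m>l$ with $\supp H\subset U_m$. By (S.2), $D_HP_l$ is the fiber of
$\tau_C\colon P_l\to\sT_CP_l$. Since $\tau_C$ induces zero on $H^*V_I$, the
map
\[
H^*V_I(A_tD_HP_l)\to H^*V_I(A_tP_l)
\]
is onto. The composites $D_HP_l\to P_l\to P_m$ and $D_HP_l\to D_H\to P_m$
are equal, because they lift the same morphism to $\one$ and
$D_HP_l\in\cT_{U_m}$. The second composite induces zero on
$H^*V_I(A_t\,\cdot\,)$. This proves the proposition for $t\in\Lambda$.

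\step{3}{Passage from $2t$ to $t$}
Assume the proposition for $2t$, and apply it $N$ times with the bound
$2R$. This gives $l=l_0<l_1<\dots<l_N=:m$. Let
$K=K_{\chi_m\langle t,\Phi\rangle}$ and $B_i=KP_{l_i}\simeq A_tP_{l_i}$. The
flow preserves $U_{l_i}$, so $B_i\in\cT_{U_{l_i}}$ and
$P_{l_i}B_i\simeq B_i$. By \eqref{local},
\[
B_iB_i\simeq KKP_{l_i}\simeq A_{2t}P_{l_i},
\]
compatibly with the transition maps. Lemma~\ref{smith} now applies for
every $I$ in the statement. Induction on $k$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{A}}

Here $\T=\R/\Z$. We test morphisms of kernels on explicit sheaves.

A \emph{probe} is a nonzero compactly supported smooth function
$g\colon Y\to[0,\infty)$ such that $\{g>a\}$ is connected for all $a\geq0$.
Put $F_g=\kk_{\{0\leq s<g(y)\}}\in\cT(Y)$. The set $\ms F_g$ lies over
$\supp g$, in the union of the zero section and the graph of $-dg$. For a
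kernel $B$, define
\[
\Theta_g^*(B):=H^*_c(Y\times\{0\};BF_g).
\]
For a real number $a$ we have
\begin{equation}\label{theta}
\Theta_g^*(K_{-a})=H_c^*(\{g>a\})\ \text{ if }a\geq0,\qquad
\Theta_g^*(K_{-a})=0\ \text{ if }a<0.
\end{equation}
So for $0\leq a<\max g$ the group $\Theta^n_g(K_{-a})$ has exactly one
nonzero element, the \emph{generator}. An inequality $g'\leq g$ gives a
morphism $F_{g'}\to F_g$. These morphisms and the morphisms $\tau$ act on
\eqref{theta} by extension by zero. Hence they send generators to
generators.

\begin{lemma}\label{blind}
Let $c\in\R$ and $d>0$ satisfy $0\notin(c,c+4d]$. Let $\varepsilon=2^{-k}$,
and let $g$ be a probe with $\max g=2\varepsilon d$. There is a compact set
$N\supset\ms F_g$ with the following property. If $c<c'<c+d$, if $\chi$ is a
cut-off equal to $1$ near $N$, and if $G=\varepsilon\chi\cdot(c'-J)$, then
every morphism $\ell\colon K_G\to\one[j]$ induces the zero map on
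$\Theta_g^*$.
\end{lemma}

\begin{proof}
Choose $l$ with $\ms F_g\subset U_l$. Take $m$ from Proposition~\ref{key},
for $t=-\varepsilon$ and $R=|c|+4d$, and put $N=\overline U_m$. By
\eqref{local}, $K_GP_i\simeq\sT_{\varepsilon c'}A_{-\varepsilon}P_i$ for
$i=l,m$.

Put $b=\varepsilon(c+4d-c')$, so that $b>\max g$. The cone $Z$ of
$\tau_b\colon K_{-b}\to\one$ is $\kk_{\Delta\times[-b,0)}[1]$. By
\eqref{dual}, $\Hom^*(K_GP_i,Z)$ is dual to
$H^*V_I(A_{-\varepsilon}P_i)$, where
$I=(-\varepsilon(c+4d),-\varepsilon c']$. The closure of $I$ lies in
$[-R,R]\setminus\{0\}$. So the restriction map
$\Hom^*(K_GP_m,Z)\to\Hom^*(K_GP_l,Z)$ is zero. Therefore the composite
$K_GP_l\to K_G\to\one[j]$ factors through $K_{-b}[j]$. Finally,
$P_lF_g\simeq F_g$, and $\Theta^*_g(K_{-b})=0$ by \eqref{theta}.
\end{proof}

In Steps 1 and 2 we first conjugate the action by a compactly supported
Hamiltonian diffeomorphism. This preserves the normalization, and the
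objects of Section~\ref{sec:key} are then those of the conjugated action.

\step{1}{Proof of {\rm (A.ii)}}
Suppose that $c=\inf J$ is finite and not attained. Choose $d>0$ with
$0\notin(c,c+4d]$. After conjugation, the open set $\{J<c+d\}$ meets the
zero section. For small $\varepsilon=2^{-k}$ there is then a probe $g$ with
$\max g=2\varepsilon d$ and $\ms F_g\subset\{J<c+d\}$.

Take $N$ and $\chi$ as in Lemma~\ref{blind}. Since $\supp\chi$ is compact,
we can choose $c'\in(c,c+d)$ with $J>c'$ on $\supp\chi$. Then $G\leq0$
everywhere, and $G>-\varepsilon d$ on $\ms F_g$. The composite of
continuation morphisms
\[
K_{-\varepsilon d}F_g\to K_GF_g\to F_g
\]
sends the generator to the generator. So $K_G\to\one$ is nonzero on
$\Theta^n_g$, contrary to the lemma.

A finite infimum is therefore attained. It is a critical value, so it is
$0$. The same applies to $-J$, which proves (A.ii).

\step{2}{Mountain passes are attained}
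For points $p_1\neq p_2$ of $M$, define
\begin{equation}\label{minimax}
c:=\inf\{h\mid p_1,p_2\text{ lie in the same component of }\{J<h\}\}.
\end{equation}
Then $\max J(p_i)\leq c<\infty$. We prove the following claim.

\smallskip
\emph{If each $p_i$ is a critical point of $J$ or satisfies $J(p_i)<c$, then
some compact connected subset of $\{J\leq c\}$ contains $p_1$ and $p_2$.}
\smallskip

Suppose that there is no such set. We construct a morphism which
contradicts Lemma~\ref{blind}.

\smallskip
\emph{(a) The probes.} Choose $d>0$ with $0\notin(c,c+4d]$. The points
$p_1,p_2$ lie in one component of $\{J<c+d\}$. The Hamiltonian
diffeomorphisms supported in this component act transitively on its pairs
of distinct points. So after conjugation we may assume that there is a
closed coordinate ball $O\subset Y$ such that
$O\times\{0\}\subset\{J<c+d\}$, and that $p_i=(y_i,0)$ with $y_i$ interior
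to $O$.

By Lemma~\ref{morse}, $p_i$ has a relatively compact open neighborhood
$N_i$ such that $N_i\cap\{J\leq c''\}$ is connected for every $c''>c$. Put
\[
Q_{i,j}=\{(y,\eta)\mid |y-y_i|\leq2^{-j}\rho,\ |\eta|\leq2^{-j}\rho\},
\qquad j\geq0 .
\]
Near $p_i$, the function $J-c$ is bounded above by a constant times the
squared distance to $p_i$. So for small $\rho>0$ we have
$Q_{i,0}\subset N_i$, and $J\leq c+4^{-j}d/4$ on $Q_{i,j}$ for all $j$.

Choose radially non-increasing bump functions $\beta_0$ and $\beta$ with
maximum $1$, supported in $O$ and in the unit ball respectively. We require
$\beta_0=1$ on both balls $\{|y-y_i|\leq\rho\}$, which is possible for
small $\rho$. Define
\[
g=2\varepsilon d\,\beta_0,\qquad
g_{i,j}(y)=2\varepsilon d\,4^{-j}\beta\bigl(2^j(y-y_i)/\rho\bigr).
\]
These are probes, and $g\geq g_{i,0}\geq g_{i,1}\geq\cdots$. Fix
$\varepsilon=2^{-k}$ so small that $\ms F_g\subset\{J<c+d\}$ and
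$\ms F_{g_{i,j}}\subset Q_{i,j}$ for all $i$ and $j$.

\smallskip
\emph{(b) The morphism.} Take $N$ from Lemma~\ref{blind}. Let $\chi$ be a
cut-off equal to $1$ near $N\cup\overline N_1\cup\overline N_2$, and put
$L=\supp\chi$. A decreasing intersection of compact connected sets is
connected. So by our supposition there is $c''\in(c,c+d)$ such that $p_1$
and $p_2$ lie in different components of $L\cap\{J\leq c''\}$. As this set
is compact, it is a disjoint union of compact sets $Z_1\ni p_1$ and
$Z_2\ni p_2$. By the choice of $N_i$, we have
$N_1\cap Z_2=N_2\cap Z_1=\varnothing$.

Choose $c'\in(c,c'')$, and a smooth function $f$ of $J$ such that
\[
\varepsilon\max(0,J-c')\leq f\leq\varepsilon\max(0,J-c),\qquad
f=\varepsilon(J-c')\ \text{ where }J\geq c''.
\]
Let $G=\varepsilon\chi\cdot(c'-J)$. The function $G+\chi f$ is non-negative
and supported in $Z_1\cup Z_2$. Write it as $f_1+f_2$, with
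$\supp f_i\subset Z_i$. Locally, $G$, $\chi f$, $f_1$ and $f_2$ are
functions of $(\varrho,J)$, so they all commute.

Put $D=D_{f_1+f_2}$. The factorization $\one\to K_{f_1}\to K_{f_1}K_{f_2}$
gives a distinguished triangle $D_{f_1}\to D\to K_{f_1}D_{f_2}$. By (S.2)
and (S.4), $K_{f_1}D_{f_2}\simeq D_{f_2}$ and
$\Hom^*(D_{f_2},D_{f_1})=0$. Thus $D\simeq D_{f_1}\oplus D_{f_2}$. Let
$\pi\colon D\to D$ be the projection onto the first summand. Since $f_2$
vanishes on $N_1$ and $f_1$ vanishes on $N_2$,
\begin{equation}\label{pi}
\pi=\mathrm{id}\ \text{ on }DF_{g_{1,0}},\qquad
\pi=0\ \text{ on }DF_{g_{2,0}}.
\end{equation}
With $E=K_{-\chi f}$ we have a distinguished triangle
\begin{equation}\label{triangle}
ED\longrightarrow E\longrightarrow K_G\xrightarrow{\ \partial\ }ED[1].
\end{equation}
Define $\ell\colon K_G\to\one[1]$ as the composite
\[
K_G\xrightarrow{\ \partial\ }ED[1]\xrightarrow{\ E\pi\ }ED[1]
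\longrightarrow E[1]\longrightarrow\one[1],
\]
in which the last arrow is the continuation morphism.

\smallskip
\emph{(c) The morphism is nonzero on $\Theta_g^*$.} Say that a number $a$ is
\emph{admissible} for a probe $g'$ if $\chi f<a<\max g'$ on $\ms F_{g'}$.
In that case let $v(g')\in\Theta^n_{g'}(E)$ be the image of the generator
under $K_{-a}F_{g'}\to EF_{g'}$. By (S.2) this class has three properties:
\begin{itemize}
\item it does not depend on $a$;
\item it maps to the generator of $\Theta_{g'}^n(\one)$;
\item if $g''\leq g'$ and some $a$ is admissible for both, then $v(g'')$
maps to $v(g')$.
\end{itemize}
The number $\varepsilon d$ is admissible for $g$ and for $g_{i,0}$. The
number $4^{-j}\varepsilon d/3$ is admissible for $g_{i,j}$ and for
$g_{i,j+1}$. So $v(g_{i,j})$ maps to $v(g_{i,0})$, which maps to $v(g)$.

Since $J(p_i)\leq c<c'$, for large $j$ we have $G>\delta$ on $Q_{i,j}$, for
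some $\delta>0$. Then $K_{-a}F_{g_{i,j}}\to K_GF_{g_{i,j}}$ factors through
$K_\delta F_{g_{i,j}}$, and $\Theta^*_{g_{i,j}}(K_\delta)=0$ by
\eqref{theta}. So $v(g_{i,j})$ maps to zero in $\Theta^n_{g_{i,j}}(K_G)$,
and hence $v(g_{i,0})$ maps to zero in $\Theta^n_{g_{i,0}}(K_G)$. By
\eqref{triangle}, $v(g_{i,0})$ lifts to $\Theta^n_{g_{i,0}}(ED)$. Let
$w_i\in\Theta^n_g(ED)$ be the image of such a lift.

Both $w_1$ and $w_2$ map to $v(g)$. So $w_1+w_2=\partial z$ for some
$z\in\Theta_g^{n-1}(K_G)$. By \eqref{pi}, $E\pi$ sends $w_1+w_2$ to $w_1$.
Therefore $\ell(z)$ is the image of $v(g)$ in $\Theta^n_g(\one)$, which is
the generator. This contradicts Lemma~\ref{blind}, and the claim follows.

\step{3}{Sublevel sets are connected}
Fix $c_0\in\R$. Every point of $\{J\leq c_0\}$ is joined, within this set,
to a point which is critical or satisfies $J<c_0$. Let $p_1\neq p_2$ be two
such points, and define $c$ by \eqref{minimax}. If $c<c_0$, they lie in one
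component of $\{J<c_0\}$.

If $c\geq c_0$, Step~2 gives a connected set $Z\subset\{J\leq c\}$
containing both points. Suppose that $c>c_0$. By Lemma~\ref{morse}, $p_1$
and $p_2$ then lie in one component of $\{J<c\}$. They are joined by a path
on which $\max J<c$, and this contradicts \eqref{minimax}. So $c=c_0$, and
$Z\subset\{J\leq c_0\}$. Thus $\{J\leq c_0\}$ is connected, and likewise
$\{J\geq c_0\}$.

\step{4}{Fibers are connected}
Suppose that $J^{-1}(c)$ is the disjoint union of nonempty closed sets
$L_1$ and $L_2$. Glue $\{J\leq c\}\times\Z/2$ to $\{J\geq c\}\times\Z/2$,
by the identity over $L_1$ and by exchanging the sheets over $L_2$. The
result is a double cover $\widetilde M\to M$, and it is connected by
Step~3. So $\widetilde M=T^*\widetilde Y$ for a connected double cover
$\widetilde Y$ of $Y$. The lift $\widetilde J$ of $J$ has a $2$-periodic
flow, so $2\widetilde J$ generates a circle action. But
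$\{\widetilde J\leq c\}$ is disconnected by construction. This contradicts
Step~3 for $\widetilde Y$, and completes the proof of Theorem~\ref{A}.
\qed

\section{Proof of Theorem \ref{B}}

\step{1}{Proof of {\rm (B.i)}}
The set $\Omega$ is connected, so we may assume that it does not lie in a
line. Then $\dim\T=2$ and $\Phi$ is a submersion on a dense open set. So
$\operatorname{int}\Omega$ is dense in $\overline\Omega$. Theorem~\ref{A},
applied to $\langle\xi,\Phi\rangle$ for $\xi\in\Lambda$, shows that every
line of rational slope meets $\Omega$ in an interval.

Any two points of $\overline\Omega$ can be approximated by two points of
$\operatorname{int}\Omega$ on such a line. Hence $\overline\Omega$ is
convex. Let $z\in\operatorname{int}\overline\Omega$. The rays from $z$ which
meet $\operatorname{int}\Omega$ form an open dense set of directions. So
some line of rational slope through $z$ meets $\Omega$ on both sides of
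$z$, and $z\in\Omega$.

It remains to consider two points of $\Omega$ on a supporting line
$\{\langle\xi,\cdot\rangle=\mathrm{const}\}$ of $\overline\Omega$. If this
line has rational slope, the segment between them lies in $\Omega$. If not,
then $X_\xi$ vanishes on their preimages and $\xi$ generates a dense
subgroup of $\T$. The preimages are then fixed, so both points equal $0$.
This proves (B.i).

\medskip
From now on, assume that the closed convex hull $\Gamma$ of $\Omega$
contains no line. Let $\mathbf V\in\cT(\ft)$ be the trace of the family
$\mathbf A$, so that $\mathbf V|_t=\Tr A_t$.

\step{2}{$\mathbf V\simeq\cE\boxtimes\kk_{[0,\infty)}$ for a sheaf $\cE$ on
$\ft$}
Let $\gamma\subset\ft^*\times\R$ be the closed convex cone generated by
$(-\Gamma)\times\{1\}$. It contains no line. By (S.3), the covectors of each
$\mathbf K_{\chi_m\Phi}P_m$ have their $(\ft^*\times\R)$-component in
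$\gamma$. This closed condition is preserved by colimits. It is also
preserved by restriction and by $!$-direct image in the remaining variables
\cite[Sections~6.3--6.4]{KS}. So it holds for $\mathbf V$, and for the cone
$W_e$ of $\tau_e\colon\mathbf V\to\sT_e\mathbf V$, for each $e>0$.

The stalk of $W_e$ at $(t,s)$ is
\[
V_{(s-e,s]}(A_t)[1]=\colim_m V_{(s-e,s]}(A_tP_m)[1].
\]
Suppose that $s\notin[0,e]$. This stalk vanishes for dyadic $t$ by
Proposition~\ref{key}, and hence for all $t$ by Lemma~\ref{dense}. Thus
every $\Tr A_t$ is locally constant away from $0$, and Lemma~\ref{const}
applies.

\step{3}{$\overline\Omega$ is a cone}
By Step~2, the stalk of $\widehat{\mathbf V}$ at $(\alpha,s)$ is
\[
R\Gamma_c\bigl(\{t\mid s+\langle t,\alpha\rangle\geq0\};\cE\bigr).
\]
So the set $S$ of those $\alpha$ over which $\widehat{\mathbf V}$ has a
nonzero stalk is invariant under positive scaling. We show that
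$\overline S=\overline\Omega$. By (S.3) and (S.5), $\widehat{\mathbf A}$
vanishes outside $\overline\Omega$. So does its trace
$\widehat{\mathbf V}$, and $S\subset\overline\Omega$.

Conversely, let $O\subset\ft^*$ be an open set meeting $\Omega$. Let $B_O$
be the $!$-direct image along $O$ of $\widehat{\mathbf A}|_O$. Since
$A_0=\one$, extension by zero and (S.5) give a morphism
$B_O\to\one[-\dim\ft]$. Choose a nonzero $F\in\cT(Y)$ such that $\ms F$ is a
compact subset of $\Phi^{-1}(O)$. For instance, move a small $F_g$ by
suitable kernels $K_H$. By \eqref{local}, (S.3) and (S.5), the sheaf
$\widehat{\mathbf A}F$ vanishes outside $\Phi(\ms F)\subset O$. So our
morphism becomes an isomorphism when applied to $F$, and it is nonzero. By
\eqref{dual}, $\Tr B_O\neq0$. Hence $O$ meets $S$.

\step{4}{Proof of {\rm (B.ii)}}
Now $\Gamma$ is a closed convex cone containing no line. Choose
$\xi\in\Lambda$ in the interior of the dual cone. By (A.ii),
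$\langle\xi,\Phi\rangle$ attains its infimum $0$ at some point $x$, and then
$\Phi(x)=0$. So $x$ minimizes $\langle\xi',\Phi\rangle$ for all $\xi'$ near
$\xi$, and it is fixed by $\T$.

Let $\Sigma$ be the cone spanned by the weights at $x$. By the local normal
form \eqref{normal}, $\Omega$ contains a neighborhood of $0$ in $\Sigma$.
Step~3 then gives $\Sigma\subset\overline\Omega$. Conversely, let
$\xi'\in\Lambda$ be non-negative on $\Sigma$. Then $x$ is a local minimum
of $\langle\xi',\Phi\rangle$. The set $\{\langle\xi',\Phi\rangle\leq0\}$ is
connected by (A.i), so $x$ is a global minimum by Lemma~\ref{morse}. Since
$\Sigma$ is a rational polyhedral cone, it follows that
$\Omega\subset\Sigma$. \qed

\section{Proof of Theorem \ref{C}}

We restrict a standard action to an invariant open set, and show that this
set is symplectomorphic to the whole manifold. The first step is a form of
the telescope construction used in \cite{EG}.

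\step{1}{A criterion}
Let $M'\subset M$ be open. Suppose that for all compact sets $K\subset M'$
and $L\subset M$ there is a Hamiltonian isotopy $(\psi_t)_{0\leq t\leq1}$ of
$M$, starting at the identity, such that
\begin{equation}\label{criterion}
\psi_t(K)\subset M'\ \text{ for all }t,\qquad\psi_1(L)\subset M'.
\end{equation}
We claim that $M'$ is symplectomorphic to $M$.

Cutting off the Hamiltonian gives an isotopy $\psi'_t$, compactly supported
in $M'$, which agrees with $\psi_t$ on $K$. The symplectomorphism
$\phi_{K,L}=(\psi_1')^{-1}\psi_1$ of $M$ fixes $K$ pointwise and maps $L$
into $M'$.

Let $(K_j)$ and $(L_j)$ be exhaustions of $M'$ and $M$ by compact sets.
Start with $\phi_0=\mathrm{id}$ and $C_0=\varnothing$. Given a
symplectomorphism $\phi_j$ and a compact set $C_j$ with
$\phi_j(C_j)\subset M'$, put
\begin{gather*}
C_{j+1}=C_j\cup L_j\cup\phi_j^{-1}(K_j),\\
\phi_{j+1}=\phi_{K,L}\circ\phi_j,\qquad\text{where }
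K=\phi_j(C_j)\cup K_j,\quad L=\phi_j(C_{j+1}).
\end{gather*}
Then $\phi_{j+1}=\phi_j$ on $C_j$, and
$K_j\subset\phi_{j+1}(C_{j+1})\subset M'$. The maps $\phi_j$ stabilize on
compact sets, and their limit is a symplectomorphism $M\to M'$.

\step{2}{Moving the momentum in one direction}
Use coordinates $(\theta,p,w)$ on $T^*\T^r\times\C$, where
$\theta\in\R^r/\Z^r$. For $m\in\Z^r$, the substitution
\[
\widetilde w=e^{2\pi i\,m\cdot\theta}w,\qquad
\widetilde p=p-\pi|w|^2m
\]
is symplectic. The flow of $h_m=-\operatorname{Im}\widetilde w$ fixes
$\theta$ and $\widetilde p$, and translates $\widetilde w$ by $t$. So along
this flow
\[
p(t)=p+\pi\,(t^2+2t\operatorname{Re}\widetilde w)\,m .
\]

Let $v\colon\R^r\to\R^{r-1}$ be a linear map such that $v(\Z^r)$ is dense,
and let $e\in\R^{r-1}$. Choose $m_k\in\Z^r$ with $|v(m_k)-e/k|<k^{-2}$. For
the flow of $h_{m_k}$ at time $t=\sqrt{ka/\pi}$, we obtain
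\begin{equation}\label{shift}
v(p(t))=v(p)+ae+o(1)\qquad\text{as }k\to\infty,
\end{equation}
uniformly for bounded $w$ and bounded $a\geq0$. This is where
irrationality is used: for a rational $v$, the term linear in $t$ could not
be made small.

\step{3}{Proof of {\rm (C.ii)} and {\rm (C.iii)}}
Let $M=T^*\T^r\times\C=T^*(\T^r\times\R)$. Let $\Omega_0\subset\R^{r-1}$ be
an open set such that the translates $\Omega_0-ae$ increase with $a$ and
cover $\R^{r-1}$. Put $M'=\{v(p)\in\Omega_0\}$. Given $K$ and $L$, choose
$a_0$ with $v(p(L))+a_0e\subset\Omega_0$. The set $v(p(K))+[0,a_0]e$ is a
compact subset of $\Omega_0$. By \eqref{shift}, for large $k$ the flow of
$h_{m_k}$ up to time $\sqrt{ka_0/\pi}$ satisfies \eqref{criterion}.

So $M'$ is symplectomorphic to $M$. The standard $\T^r$-action on $M'$ has
momentum image $v^{-1}(\Omega_0)$. For (C.ii), take $r=3$, $e=(0,1)$ and
\[
v(p)=(p_1+\sqrt2\,p_3,\ p_2+\sqrt3\,p_3),\qquad\Omega_0=\{v_2>-|v_1|\}.
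\]
For (C.iii), take $r=2$, $e=1$, $v(p)=p_1+\sqrt2\,p_2$ and
$\Omega_0=(0,\infty)$.

\step{4}{Proof of {\rm (C.i)}}
Let $M=T^*\R^2\times T^*\R^2\times\C=\R^{10}$, with $\T^2$ rotating the two
planes. On the $i$-th factor, with coordinates $(q_i,\eta_i)$, write
\[
q_i=e^{\rho_i}(\cos2\pi\theta_i,\sin2\pi\theta_i),\qquad
b_i=q_i\cdot\eta_i .
\]
Let $p_i$ be the momentum of the $i$-th rotation. Where $q_i\neq0$, the
pairs $(\theta_i,p_i)$ and $(\rho_i,b_i)$ are canonical coordinates. They
identify $\{q_1\neq0,\ q_2\neq0\}$ with $T^*\T^2\times T^*\R^2\times\C$.
With $v(p)=p_1+\sqrt2\,p_2$ and $e=1$, put
\[
O=\{b_1>1,\ b_2>1\},\qquad
M'=M\setminus\bigl(\partial O\cap\{v(p)\leq0\}\bigr).
\]
The set $M'$ is open and invariant.

Let $\chi(b_1,b_2)$ be a smooth function which equals $1$ near
$[1,\infty)^2$ and is supported in $(1/2,\infty)^2$. Then $\chi h_m$ extends
by zero to a smooth function on $M$. Its flow preserves $b_i$, $\theta$,
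$\widetilde p$ and $\operatorname{Im}\widetilde w$, and moves $\rho_i$ and
$\operatorname{Re}\widetilde w$ at constant speed. So it is complete and
preserves $\partial O$. On $\partial O$ it coincides with the flow of $h_m$.

If $K\subset M'$ is compact, then $K\cap\partial O$ is a compact subset of
$\{v(p)>0\}$. Applying \eqref{shift} to $K\cap\partial O$ and
$L\cap\partial O$ gives \eqref{criterion}. Hence $M'$ is symplectomorphic
to $\R^{10}$. If $v(p)\leq0$, the fiber over $p$ of the momentum map on $M'$
misses $\partial O$, but it meets both $O$ and $M\setminus\overline O$. So
it is disconnected. \qed

\section{Appendix}

\subsection{Local form of a momentum map}

Near a fixed point $x$ there are Darboux coordinates $z\in\C^n$ in which
\begin{equation}\label{normal}
\Phi(z)=\Phi(x)+\pi\sum_j|z_j|^2w_j ,
\end{equation}
where the $w_j\in\Lambda^*$ are the \emph{weights} at $x$ \cite{GS}.

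\begin{lemma}\label{morse}
Let $J$ generate a circle action, and let $c\in\R$.
\begin{enumerate}[\rm(1)]
\item Suppose that $J(p)<c$, or that $p$ is a critical point with $J(p)=c$.
Then $p$ has arbitrarily small open neighborhoods $N$ such that
$N\cap\{J\leq c''\}$ is connected for all $c''>c$.
\item Let $Z\subset\{J\leq c\}$ be connected. Then either $Z$ consists of
local minima of $J$ at the level $c$, or $Z$ contains no such point and
$Z\cap\{J<c\}$ lies in one component of $\{J<c\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $J(p)<c$, take a ball inside $\{J<c\}$. Otherwise take a ball in the
coordinates \eqref{normal}; the intersection is then star-shaped.

(2) Let $J(x)=c$, and suppose that $x$ is not a local minimum. Then $x$ has
arbitrarily small neighborhoods $N$ such that $N\cap\{J<c\}$ is connected
and dense in $N\cap\{J\leq c\}$. This is clear at a regular point. At a
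critical point it holds because the index in \eqref{normal} is even. So
each point of $\{J\leq c\}$ is either a local minimum at the level $c$, or
lies in the closure of exactly one component of $\{J<c\}$. The resulting
map from $\{J\leq c\}$ to $\{*\}\cup\pi_0(\{J<c\})$ is locally constant.
\end{proof}

\subsection{Two lemmas on sheaves}

\begin{lemma}\label{const}
Let $F\in\cT(X)$. If the restriction of $F$ to each line $\{x\}\times\R$ is
locally constant away from $0$, then
$F\simeq F|_{s=0}\boxtimes\kk_{[0,\infty)}$.
\end{lemma}

\begin{proof}
On each line the microsupport lies in $\{\sigma\geq0\}$, so the restriction
is constant on $[0,\infty)$. The compactly supported cohomology vanishes on
$\R$ and on $[0,\infty)$, hence on $(-\infty,0)$. So the constant value on
$(-\infty,0)$ is zero. Thus $F$ vanishes on $\{s<0\}$, and is constant along
the fibers of $X\times[0,\infty)\to X$.
\end{proof}

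\begin{lemma}\label{dense}
Let $W$ be a sheaf on a real vector space $E$ with
$\MS(W)\subset E\times\gamma$, where $\gamma$ is a closed convex cone
containing no line. If the stalks of $W$ vanish on a dense subset of an
open set $O$, then $W|_O=0$.
\end{lemma}

\begin{proof}
Let $\delta$ be the negative of the dual cone of $\gamma$; it has nonempty
interior. By \cite[Proposition~5.2.3]{KS}, $W$ is the inverse image of a
sheaf for the topology whose open sets are the open $U\subset E$ with
$U+\delta=U$. Represent a germ at $x\in O$ by a cohomology class over such
a set $U$. Choose $z\in U\cap O\cap(x-\operatorname{int}\delta)$ with
$W_z=0$. The class vanishes on some neighborhood of $z$ in this topology.
That neighborhood contains $x$, so the germ is zero.
\end{proof}

\subsection{Liouville manifolds}\label{sec:liouville}

A \emph{Liouville manifold} is an exact symplectic manifold with a complete
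Liouville vector field and an exhaustion by compact domains along whose
boundaries this field points outwards. Cotangent bundles are examples.
Eliashberg and Gromov proved the following theorem \cite{EG}; see also
\cite[Remark~1.2]{EOY}. If a homotopy equivalence between two Liouville
manifolds is covered by an isomorphism of their symplectic tangent bundles,
then the two manifolds become symplectomorphic after multiplication by
$\C^2$.

Let $X$ be as in Corollary~\ref{liouville}. Choose a real vector bundle of
large rank over $X$ whose total space $Y$ has $TY\otimes\C$ stably
isomorphic to $TX$. The theorem applies to $T^*Y$ and $X\times\C^k$, where
$k$ is chosen so that the dimensions agree. So
$X\times\C^{k+2}\simeq T^*(Y\times\R^2)$. Let the torus act trivially on
$\C^{k+2}$. This leaves the momentum image unchanged, multiplies level and
sublevel sets by $\C^{k+2}$, and only adds zero weights. Theorems~\ref{A}
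and \ref{B} for $X$ follow, with the appropriate additive constant in the
momentum map. \qed

\begin{thebibliography}{99}

\bibitem{AS} M.~S. Atallah and E.~Shelukhin, \emph{Hamiltonian no-torsion},
arXiv:2008.11758.

\bibitem{At} M.~F. Atiyah, \emph{Convexity and commuting Hamiltonians},
Bull. London Math. Soc. 14 (1982), 1--15.

\bibitem{Ch} S.-F. Chiu, \emph{Nonsqueezing property of contact balls},
Duke Math. J. 166 (2017), 605--655.

\bibitem{EG} Y.~Eliashberg and M.~Gromov, \emph{Convex symplectic
manifolds}, Proc. Sympos. Pure Math. 52, Part 2 (1991), 135--162.

\bibitem{EOY} Y.~Eliashberg, N.~Ogawa and T.~Yoshiyasu, \emph{Stabilized
convex symplectic manifolds are Weinstein}, arXiv:2003.12251.

\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{Convexity properties of
the moment mapping}, Invent. Math. 67 (1982), 491--513.

\bibitem{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf
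quantization of Hamiltonian isotopies and applications to
nondisplaceability problems}, Duke Math. J. 161 (2012), 201--245.

\bibitem{GuS} S.~Guillermou and P.~Schapira, \emph{Microlocal theory of
sheaves and Tamarkin's non displaceability theorem}, arXiv:1106.1576.

\bibitem{HH} P.~Heinzner and A.~Huckleberry, \emph{K\"ahlerian potentials
and convexity properties of the moment map}, Invent. Math. 126 (1996),
65--84.

\bibitem{HNP} J.~Hilgert, K.-H. Neeb and W.~Plank, \emph{Symplectic
convexity theorems and coadjoint orbits}, Compositio Math. 94 (1994),
129--180.

\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds},
Springer, 1990.

\bibitem{Kn} F.~Knop, \emph{Convexity of Hamiltonian manifolds},
J. Lie Theory 12 (2002), 571--582.

\bibitem{Ku} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).

\bibitem{KSZ} C.~Kuo, V.~Shende and B.~Zhang, \emph{On the Hochschild
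cohomology of Tamarkin categories}, arXiv:2312.11447.

\bibitem{MN} A.~Marinkovi\'c and K.~Niederkr\"uger-Eid, \emph{Symplectic
circle actions on manifolds with contact type boundary}, arXiv:2203.08288.

\bibitem{PRV} \'A.~Pelayo, T.~S. Ratiu and S.~V\~u Ng\d{o}c, \emph{The
affine invariant of generalized semitoric systems}, arXiv:1307.7516.

\bibitem{Pr} E.~Prato, \emph{Convexity properties of the moment map for
certain non-compact manifolds}, Comm. Anal. Geom. 2 (1994), 267--278.

\bibitem{RS} M.~Robalo and P.~Schapira, \emph{A lemma for microlocal sheaf
theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54
(2018), 379--391.

\bibitem{Se} P.~Seidel, \emph{The equivariant pair-of-pants product in
fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015), 942--1007.

\bibitem{SZ} E.~Shelukhin and J.~Zhao, \emph{The $\Z/p\Z$-equivariant
product-isomorphism in fixed point Floer cohomology}, arXiv:1905.03666.

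\bibitem{Sj} R.~Sjamaar, \emph{Convexity properties of the moment mapping
re-examined}, Adv. Math. 138 (1998), 46--91.

\bibitem{Ta} D.~Tamarkin, \emph{Microlocal condition for
non-displaceability}, arXiv:0809.1584.

\bibitem{Tr} D.~Treumann, \emph{Smith theory and geometric Hecke algebras},
arXiv:1107.3798.

\bibitem{Va} U.~Varolgunes, \emph{Mayer--Vietoris property for relative
symplectic cohomology}, Geom. Topol. 25 (2021), 547--642.

\bibitem{Zh} B.~Zhang, \emph{Capacities from the Chiu--Tamarkin complex},
arXiv:2103.05143.

\end{thebibliography}

\end{document}
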